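\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\one}{\mathbf 1}
\newcommand{\hA}{\mathcal A}\newcommand{\hB}{\mathcal B}
\newcommand{\hF}{\mathcal F}\newcommand{\hH}{\mathcal H}
\newcommand{\hK}{\mathcal K}\newcommand{\hM}{\mathcal M}
\newcommand{\hP}{\mathcal P}\newcommand{\hQ}{\mathcal Q}
\newcommand{\hX}{\mathcal X}\newcommand{\hY}{\mathcal Y}
\newcommand{\hZ}{\mathcal Z}
\newcommand{\Lin}[1]{\mathcal L(#1)}
\newcommand{\no}[1]{\left\|#1\right\|}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\kb}[2]{|#1\rangle\langle#2|}
\newcommand{\kket}[1]{|#1\rangle\!\rangle}
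\newcommand{\tr}{\operatorname{tr}}

\title{Causal Unitaries Admit Causally Faithful Circuits\\ Approximately, but Not Exactly}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The dilation theorem for quantum supermaps turns a no-signalling condition into a circuit. We ask whether this remains possible when inputs and outputs are related by an arbitrary causal structure. We prove that every unitary on finite dimensional systems can be implemented, to any accuracy, with shared entanglement and one round of messages, each travelling from an input to an output that it influences. This yields a characterization of the channels and supermaps that can be approximated by circuits of prescribed connectivity. The proof rests on a localization theorem: any finite family of unitary matrices can be approximately encoded so that commuting members act on disjoint tensor factors. We then exhibit a nine-qubit unitary, with four inputs and four outputs, that has no exact finite dimensional circuit matching its causal structure. This disproves the causal decomposition hypothesis of Lorenz and Barrett. In infinite dimension, even approximate implementation can fail.
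\end{abstract}

\section{Introduction}

A \emph{quantum supermap} takes quantum devices as its arguments and returns a new device \cite{CDP1,CDP2}. Supermaps are defined by consistency requirements alone, so a theorem is needed to show that they can be built. Such theorems are known for one slot \cite{CDP1}, for totally ordered slots \cite{CDP2}, and for causally separable supermaps \cite{WAB,WP}. Chiribella, Toigo and Umanit\`a \cite{CTU} extended the one-slot theorem to normal supermaps in infinite dimension.

In the Schr\"odinger picture, the one-slot theorem says that a deterministic supermap acts on a channel $\mathsf E$ as
\begin{equation}\label{eq:oneslot}
\mathsf E\mapsto \mathsf D\circ(\mathsf E\otimes\mathsf{id})\circ\mathsf V ,
\end{equation}
where $\mathsf V$ and $\mathsf D$ are fixed channels. The reason is that the output of the slot cannot signal to its input, and one absence of signalling can always be turned into the absence of a wire \cite{ESW,SW}.

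Devices placed in spacetime, or at the nodes of a network, are only partially ordered. Many no-signalling conditions then hold at once, and the question is whether a single circuit can account for all of them. For general channels it cannot, as the Popescu--Rohrlich box shows \cite{BGNP}. The substantial question concerns \emph{reversible} transformations: if a unitary respects a causal structure, can it be implemented by communicating only along that structure?

Lorenz and Barrett \cite{LB} hypothesized a positive answer. They conjectured that every finite dimensional unitary has a \emph{causally faithful} decomposition, with a path from an input to an output exactly when the former influences the latter, provided the wires may carry direct sum structure (see also \cite{VKB}). They proved this when there are at most three inputs or at most three outputs, and in some further cases. Decompositions were later obtained for one-dimensional cellular automata \cite{VMA}, and van der Lugt and Lorenz \cite{LL} determined the causal structures for which ordinary unitary circuits suffice. The construction of Arrighi, Nesme and Werner \cite{ANW} applies to every unitary, but in general it creates paths where there is no influence. To our knowledge the general problem has been open, both in exact and in approximate form.

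Our main result (Theorem \ref{thm:main}) is that every finite dimensional unitary can be implemented, with arbitrarily small error, by the following sequence of operations:
\begin{enumerate}
\item distribute a fixed entangled state;
\item at each input, apply a channel to that input and to the local part of the state;
\item send one message from each input to each output \emph{that it influences};
\item at each output, apply a channel to the messages received and to the local part of the state.
\end{enumerate}
When all messages are permitted, this is the known universality of instantaneous nonlocal computation \cite{Vaidman,Buhrman,BK}. Dolev \cite{Dolev} showed that a spacetime protocol, once it is given, can be rearranged so that only the causal relations between its input and output points matter. For Clifford unitaries the statement follows from gate teleportation \cite{GC}. What is new here is that the no-influence conditions alone produce the protocol, for every unitary and every causal structure.

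There are two differences from Eq.~\eqref{eq:oneslot}: the implementation is approximate, and the systems are finite dimensional. Both are unavoidable. Our second result (Theorem \ref{thm:exact}) is an explicit unitary with four inputs and four outputs that has no exact causally faithful circuit with finite dimensional wires, even when arbitrary quantum operations and shared entanglement are allowed. Thus the Lorenz--Barrett hypothesis is false, already for the smallest numbers of inputs and outputs left open in \cite{LB}. Our third result (Proposition \ref{prop:infinite}), a short consequence of $\mathrm{MIP}^*=\mathrm{RE}$, is that the main theorem fails on separable Hilbert spaces.

Section \ref{sec:prelim} fixes the notation. Section \ref{sec:loc} proves the localization theorem on which the main result rests. Section \ref{sec:main} derives the main result and applies it to supermaps with partially ordered slots and to the summoning of quantum subsystems. Sections \ref{sec:exact} and \ref{sec:infinite} contain the two impossibility results.

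\section{Preliminaries and notations}\label{sec:prelim}

Except in Section \ref{sec:infinite}, Hilbert spaces are complex and finite dimensional. We write $\Lin\hH$ for the operators on $\hH$ and $\no\cdot$ for the operator norm, and we often omit tensor factors equal to the identity. Channels act in the Schr\"odinger picture, and their distance is the diamond norm. If $V,W$ are isometries, the channels $V\cdot V^*$ and $W\cdot W^*$ are at distance at most $2\no{V-W}$. An operator on $\bigotimes_{s\in S}\hK_s$ is \emph{supported} on $S'\subset S$ if it acts as the identity on the other factors.

A bar denotes the conjugate space or operator. For $a\in\Lin\hH$ we put $\kket a=\sum_k af_k\otimes\bar f_k\in\hH\otimes\bar\hH$, where $(f_k)$ is an orthonormal basis. Then $(u\otimes\bar u)\kket a=\kket{uau^*}$, and the reduced operator of $\kket a$ on $\hH$ is $aa^*$.

A \emph{causal structure} is a relation $R\subset I\times J$ between two disjoint finite sets. It refers to channels from $\hA=\bigotimes_{i\in I}\hA_i$ to $\hB=\bigotimes_{j\in J}\hB_j$. For a unitary $U:\hA\to\hB$, input $i$ \emph{does not influence} output $j$ if
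\begin{equation}\label{eq:noinfl}
[\,U^*bU,\,a\,]=0\qquad\forall a\in\Lin{\hA_i},\ \forall b\in\Lin{\hB_j}.
\end{equation}
This is the usual no-signalling condition. We say that $U$ \emph{respects} $R$ if Eq.~\eqref{eq:noinfl} holds for all $(i,j)\notin R$.

\begin{definition}
An \emph{$R$-circuit} is a finite acyclic circuit of channels, including state preparations and partial traces, with no directed path from input $i$ to output $j$ unless $(i,j)\in R$. An \emph{$R$-network} is an $R$-circuit of the form
\[
\rho\mapsto\Big(\bigotimes_{j\in J}\mathsf D_j\Big)\Big(\bigotimes_{i\in I}\mathsf E_i\Big)(\rho\otimes\omega).
\]
Here $\omega$ is a state on $\bigotimes_i\hA'_i\otimes\bigotimes_j\hB'_j$, the \emph{sender} $\mathsf E_i$ is a channel from $\hA_i\otimes\hA'_i$ to $\bigotimes_{j:(i,j)\in R}\hK_{ij}$, and the \emph{receiver} $\mathsf D_j$ is a channel from $\hB'_j\otimes\bigotimes_{i:(i,j)\in R}\hK_{ij}$ to $\hB_j$.
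\end{definition}

\begin{definition}
An \emph{$R$-dilation} of a channel $\mathsf C$ consists of a unitary $U:\hP\otimes\hA\to\hF\otimes\hB$ and a unit vector $p\in\hP$ such that
\[
\mathsf C(\rho)=\tr_\hF\big[U(\kb pp\otimes\rho)U^*\big]
\]
and Eq.~\eqref{eq:noinfl} holds for all $(i,j)\notin R$. No condition is imposed on $\hP$ or $\hF$.
\end{definition}

\begin{example}\label{ex:gates}
Let $G_j$ ($j\in J$) be commuting unitaries on $\hP_0\otimes\hA\otimes\hB$. Suppose that $G_j$ acts as the identity on $\hB_k$ for $k\ne j$, and on $\hA_i$ for $(i,j)\notin R$. Then $U=\prod_jG_j$ satisfies $U^*bU=G_j^*bG_j$ for $b\in\Lin{\hB_j}$. Hence $U$, with any unit vector in $\hP=\hP_0\otimes\hB$ and with $\hF=\hP_0\otimes\hA$, is an $R$-dilation. Applying the gates $G_j$ one after another does not in general give an $R$-circuit.
\end{example}

\section{Localization of commuting unitaries}\label{sec:loc}

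Two commuting matrix algebras can be embedded in different tensor factors; this is the finite dimensional case of Tsirelson's problem \cite{ScW}. Here we treat an arbitrary pattern of commutation relations.

Fix a finite set $N$ with a symmetric irreflexive relation $\perp$. A \emph{$\perp$-family} on $\hH$ is a family of unitaries $(u_v)_{v\in N}$ such that $u_v$ and $u_w$ commute whenever $v\perp w$.

\begin{definition}
Let $N_0\subset N$ and $\delta\ge0$. A \emph{$\delta$-localization} of $(u_v)_{v\in N_0}$ consists of a finite tensor product $\hK=\bigotimes_{s\in S}\hK_s$, an isometry $V:\hH\to\hK$, and unitaries $\tilde u_v$ supported on sets $S_v\subset S$, such that
\[
S_v\cap S_w=\emptyset\quad\text{if }v\perp w,\qquad\qquad \no{\tilde u_vV-Vu_v}\le\delta\quad\forall v\in N_0 .
\]
The elements of $S$ are called \emph{sites}. A family is \emph{local} if it has a $0$-localization.
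\end{definition}

\begin{theorem}[Localization]\label{thm:loc}
Every $\perp$-family has a $\delta$-localization for every $\delta>0$.
\end{theorem}

\begin{remark}
The proof localizes one more unitary $u_e$ at each step. The state $\psi$ is stored as $g^*\psi$, together with a reference frame that records the random unitary $g$ in many copies. The other unitaries act on the frame. To apply $u_e$, it suffices to estimate the matrix $g^*u_eg$ and to apply the estimate to $g^*\psi$. The estimate is obtained from swap tests. These have the two properties we need: a swap is a tensor product over the sites, and it commutes with $u\otimes u$.

Encodings relative to a quantum reference frame appear in \cite{KMP,HNPS}, and the swap test in \cite{BCWW}. The requirement that the estimate leave every commuting unitary locally accessible was suggested by robust non-interactive multiparty computation \cite{Beimel}.
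\end{remark}

We need two lemmas. The first is a form of the measurement of a nonlocal parity with an entangled pointer \cite{AA}.

\begin{lemma}\label{lem:parity}
Let $e\in N\setminus N_0$. Let $(h_v)_{v\in N_0}$ be unitaries on $\hK=\bigotimes_{s\in S}\hK_s$, supported on sets $S_v$ with $S_v\cap S_w=\emptyset$ for $v\perp w$. For each $s$, let $\Sigma_{1,s},\dots,\Sigma_{L,s}$ be commuting self-adjoint unitaries on $\hK_s$. Put $\Sigma_\ell=\bigotimes_s\Sigma_{\ell,s}$, and let $\Pi_b$, $b\in B=\{\pm1\}^L$, be the joint spectral projections of $\Sigma_1,\dots,\Sigma_L$. Suppose that $h_v$ commutes with every $\Sigma_\ell$ whenever $v\perp e$.

Then, for any unitaries $w_b$ on a space $\hZ$, the family on $\hK\otimes\hZ$ formed by $h_v\otimes\one$ $(v\in N_0)$ and $h_e=\sum_b\Pi_b\otimes w_b$ is local.
\end{lemma}

\begin{proof}
Regard $B$ as a multiplicative group. Add one site $\hZ$, and a site $\hM_s=\ell^2(B)$ for each $s\in S$. Let $\mu_b\in\bigotimes_s\hM_s$ be the normalized sum of the basis vectors $\ket{(m_s)_s}$ with $\prod_sm_s=b$, and define the isometry
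\[
W\kappa=\sum_b\Pi_b\kappa\otimes\mu_b,\qquad\kappa\in\hK\otimes\hZ .
\]
Let $C_s$ be the unitary on $\hK_s\otimes\hM_s$ that multiplies $m_s$ by the joint eigenvalue of $\Sigma_{1,s},\dots,\Sigma_{L,s}$. With $C=\bigotimes_sC_s$ we have $W\kappa=C(\kappa\otimes\mu_1)$, where $1$ is the unit of $B$.

For $v\in N_0$ with $v\perp e$, put $\tilde h_v=h_v$. Since $h_v$ commutes with each $\Pi_b$, we have $\tilde h_vW=Wh_v$. For the other $v\in N_0$, put $\tilde h_v=Ch_vC^*$. Again $\tilde h_vW=Wh_v$, and $\tilde h_v$ is supported on the sites $\hK_s,\hM_s$ with $s\in S_v$. Finally put
\[
\tilde h_e=\sum_{m\in B^S}\kb mm\otimes w_{\prod_sm_s} .
\]
Then $\tilde h_eW=Wh_e$. This unitary is supported on $\hZ$ and the sites $\hM_s$, none of which is used by $\tilde h_v$ when $v\perp e$.
\end{proof}

The second lemma is a law of large numbers. For $c\in\Lin{\hK\otimes\hH}$, let $c_\ell$ be the operator on $\hK^{\otimes L}\otimes\hH$ that acts as $c$ on the $\ell$-th copy of $\hK$ and on $\hH$. Put $[c]=L^{-1}\sum_{\ell=1}^Lc_\ell$.

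\begin{lemma}\label{lem:lln}
Let $\chi\in\hK$ and $h\in\hH$ be unit vectors, and put $m(c)=(\chi^*\otimes\one)c(\chi\otimes\one)\in\Lin\hH$. Then
\[
\no{[c^{(1)}]\cdots[c^{(r)}](\chi^{\otimes L}\otimes h)-\chi^{\otimes L}\otimes m(c^{(1)})\cdots m(c^{(r)})h}\le\frac r{\sqrt L}\prod_{k=1}^r\|c^{(k)}\| .
\]
\end{lemma}

\begin{proof}
We have $(c_\ell-m(c))(\chi^{\otimes L}\otimes h)=(\one-\kb\chi\chi)_\ell\,c_\ell(\chi^{\otimes L}\otimes h)$. This vector has norm at most $\no c$. It is orthogonal to $\chi$ in the $\ell$-th factor and equal to $\chi$ in the other copies of $\hK$. The $L$ vectors are therefore mutually orthogonal, which proves the case $r=1$. The general case follows by telescoping, since $[c]$ and $m(c)$ have norm at most $\no c$.
\end{proof}

In the induction step it is essential that the new family satisfy \emph{all} the commutation relations exactly, including those of the unitaries that have not been localized yet.

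\begin{proposition}\label{prop:step}
Let $(u_v)_{v\in N}$ be a $\perp$-family on $\hH$ such that $(u_v)_{v\in N_0}$ is local, and let $e\in N\setminus N_0$. For every $\delta>0$ there exist a $\perp$-family $(u'_v)_{v\in N}$ on a space $\hH'$ and an isometry $F:\hH\to\hH'$ such that $(u'_v)_{v\in N_0\cup\{e\}}$ is local and
\[
\no{u'_vF-Fu_v}\le\delta\qquad\forall v\in N .
\]
\end{proposition}

\begin{proof}
Let $V,\tilde u_v,S_v$ be a $0$-localization of $(u_v)_{v\in N_0}$ on $\hK=\bigotimes_s\hK_s$.

We may assume that all the $u_v$ fix a unit vector $\Omega$. Indeed, we can replace $\hH$ by $\hH\oplus\C\Omega$ and $u_v$ by $u_v\oplus1$. To see that the subfamily stays local, add to each $S_v$ a new qubit used by no other unitary, and replace $\tilde u_v$ by its version controlled on that qubit. Add also one qubit outside all the supports. Then encode $\psi\in\hH$ as $V\psi\otimes\ket{1\dots1}$, and $\Omega$ as $\kappa\otimes\ket{0\dots0}$ for a fixed unit vector $\kappa\in\hK$.

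\medskip\noindent\emph{The new space.}
Let $d=\dim\hH$, let $(f_k)$ be an orthonormal basis of $\hH$, and let $u_e=\sum_{\lambda\in\Lambda}\lambda P_\lambda$ be the spectral decomposition. Let $G$ be the compact group of the unitaries on $\hH$ that fix $\Omega$, with normalized Haar measure $dg$. Define spaces and unit vectors
\begin{align*}
\hX&=\hH\otimes\C^d, & \varphi_g&=d^{-1/2}\sum_kgf_k\otimes\ket k\qquad(g\in G),\\
\hY&=\hH\otimes\bar\hH\otimes\C^\Lambda, & \tau&=d^{-1/2}\sum_\lambda\kket{P_\lambda}\otimes\ket\lambda .
\end{align*}
For an integer $L$, to be chosen later, put $\sigma=\int_G\kb{\varphi_g}{\varphi_g}^{\otimes L}\,dg$ and
\[
\hH'=\hX^{\otimes L}\otimes\bar\hX^{\otimes L}\otimes\hY^{\otimes L}\otimes\hH,\qquad
\Xi=\kket{\sigma^{1/2}}\otimes\tau^{\otimes L}\otimes\Omega .
\]
We call the last factor of $\hH'$ the \emph{target}. For $v\ne e$, put $x_v=u_v\otimes\one$ on $\hX$. On $\hY$ put $y_v=u_v\otimes\bar u_v\otimes\one$ if $v\perp e$, and $y_v=\one$ otherwise. Define
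\begin{equation}\label{eq:new}
u'_v=x_v^{\otimes L}\otimes\bar x_v^{\otimes L}\otimes y_v^{\otimes L}\otimes\one\qquad(v\ne e).
\end{equation}
These unitaries satisfy the commutation relations among the indices $v\ne e$, because these relations hold in each factor. Moreover $u'_v\Xi=\Xi$. Indeed, $x_v\varphi_g=\varphi_{u_vg}$, so $x_v^{\otimes L}$ commutes with $\sigma$. Also $y_v\tau=\tau$, since $u_v$ commutes with each $P_\lambda$ when $v\perp e$.

\medskip\noindent\emph{The encoding and the estimate.}
Consider the following operators on $\hX\otimes\hY\otimes\hH$. The swap $\Sigma$ exchanges the first factors of $\hX$ and $\hY$. The operator $\Delta=\sum_\lambda\lambda\kb\lambda\lambda$ acts on $\C^\Lambda$. The operator $T=d\sum_{k,l}\kb kl\otimes\kb{f_k}{f_l}$ acts on $\C^d$ and the target. Put
\[
c_\psi=\kb\psi\Omega\,T\quad(\psi\in\hH),\qquad\qquad c_e=d\,\Sigma\,\Delta\,T,
\]
where $\kb\psi\Omega$ acts on the first factor of $\hX$.

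Let $m_g$ be the map $m$ of Lemma \ref{lem:lln} for the vector $\chi_g=\varphi_g\otimes\tau$. For an operator $a$ on the first factor of $\hX$,
\[
m_g(aT)=\sum_{k,l}\langle gf_k,agf_l\rangle\kb{f_k}{f_l}=g^*ag .
\]
The expectation of $d\,\Sigma\Delta$ in the vector $\tau$ is $\sum_\lambda\lambda\tr_2[\Sigma(\one\otimes P_\lambda)]=u_e$, acting on the first factor of $\hX$. Therefore
\begin{equation}\label{eq:means}
m_g(c_\psi)=\kb{g^*\psi}\Omega,\qquad m_g(c_e)=g^*u_eg .
\end{equation}

Define $\Theta=[c_e]$ and the linear map $F_0\psi=[c_\psi]\,\Xi$. For $v\ne e$ we have $u'_v[c_\psi]u_v'^*=[c_{u_v\psi}]$, because $u_v\Omega=\Omega$. Hence
\begin{equation}\label{eq:cov}
u'_vF_0=F_0u_v\qquad(v\ne e).
\end{equation}
Write $\Xi_g=\chi_g^{\otimes L}\otimes\Omega$. By Lemma \ref{lem:lln} and Eq.~\eqref{eq:means}, the relations
\begin{align*}
[c_\psi]\,\Xi_g&\approx\chi_g^{\otimes L}\otimes g^*\psi,\\
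\Theta[c_\psi]\,\Xi_g&\approx\chi_g^{\otimes L}\otimes g^*u_e\psi,\\
\Theta^*\Theta[c_\psi]\,\Xi_g&\approx\chi_g^{\otimes L}\otimes g^*\psi
\end{align*}
hold up to errors $O(L^{-1/2})$, uniformly in $g$ and in the unit vector $\psi$. Since $\kket{\sigma^{1/2}}$ purifies $\sigma$, every operator $Q$ that acts as the identity on $\bar\hX^{\otimes L}$ satisfies
\[
\no{Q\Xi}^2=\int_G\no{Q\Xi_g}^2dg .
\]
Take $Q$ equal to $[c_\psi]$, to $\Theta[c_\psi]-[c_{u_e\psi}]$, and to $(\Theta^*\Theta-\one)[c_\psi]$. We obtain, as $L\to\infty$,
\begin{equation}\label{eq:limits}
\no{F_0^*F_0-\one}\to0,\qquad\no{\Theta F_0-F_0u_e}\to0,\qquad\no{(\Theta^*\Theta-\one)F_0}\to0 .
\end{equation}

\medskip\noindent\emph{The unitary $u'_e$.}
Write $\hH'=\hH_0\otimes\hZ$. Here $\hH_0=(\hH\otimes\bar\hH\otimes\hH\otimes\bar\hH)^{\otimes L}$ collects the copies of $\hH$ and $\bar\hH$ inside the spaces $\hX$, $\bar\hX$ and $\hY$, while $\hZ$ collects the remaining factors, including the target. The swaps $\Sigma_1,\dots,\Sigma_L$ act on $\hH_0$ and commute. If $\Pi_b$ are their joint spectral projections, then
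\[
\Theta=\sum_b\Pi_b\otimes\Theta_b,\qquad\Theta_b=\frac dL\sum_\ell b_\ell\,\Delta_\ell T_\ell\in\Lin\hZ .
\]
Choose unitaries $w_b$ with $\Theta_b=w_b|\Theta_b|$, and define $u'_e=\sum_b\Pi_b\otimes w_b$.

If $v\perp e$, then $u'_v$ acts as $u_v\otimes u_v$ on each swapped pair and as the identity on $\hZ$, so it commutes with $u'_e$. Thus $(u'_v)_{v\in N}$ is a $\perp$-family. Moreover $\Theta=u'_e|\Theta|$, whence
\[
\no{(u'_e-\Theta)F_0}=\no{(\one-|\Theta|)F_0}\le\no{(\one-\Theta^*\Theta)F_0} .
\]
By Eqs.~\eqref{eq:cov} and \eqref{eq:limits}, the isometry $F=F_0(F_0^*F_0)^{-1/2}$ satisfies $\no{u'_vF-Fu_v}\le\delta$ for all $v$ when $L$ is large enough.

\medskip\noindent\emph{Locality.}
Apply $V$ to each copy of $\hH$ in $\hH_0$, and $\bar V$ to each copy of $\bar\hH$. This gives an isometry
\[
V_0:\hH_0\to\bigotimes_{s\in S}(\hK_s\otimes\bar\hK_s\otimes\hK_s\otimes\bar\hK_s)^{\otimes L}.
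\]
For $v\in N_0$, let $h_v$ be the unitary on this tensor product obtained by writing $\tilde u_v$ in place of $u_v$ in Eq.~\eqref{eq:new}. It is supported on $S_v$, and $V_0\otimes\one_\hZ$ intertwines $u'_v$ with $h_v\otimes\one_\hZ$.

Likewise, $V_0$ intertwines $\Sigma_\ell$ with the swap $\tilde\Sigma_\ell$ of the corresponding two copies of $\hK$. This swap is the tensor product over $s$ of the swaps of the two copies of $\hK_s$, and for fixed $s$ the $L$ swaps commute. If $v\perp e$, then $h_v$ acts as $\tilde u_v\otimes\tilde u_v$ on the two copies of $\hK$, so it commutes with $\tilde\Sigma_\ell$. Lemma \ref{lem:parity} therefore applies. Composing its isometry with $V_0\otimes\one_\hZ$ gives a $0$-localization of $(u'_v)_{v\in N_0\cup\{e\}}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:loc}]
The empty subfamily is local, with the single site $\hH$. Apply Proposition \ref{prop:step} once for each element of $N$, with error $\delta/|N|$. The last family is local. Compose the $|N|$ isometries $F$ with the isometry of its $0$-localization. The errors add up to at most $\delta$.
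\end{proof}

\section{Dilation over an arbitrary causal structure}\label{sec:main}

\begin{theorem}[Dilation over a causal structure]\label{thm:main}
Let $R\subset I\times J$, and let $\mathsf C$ be a channel from $\hA$ to $\hB$. The following are equivalent:
\begin{itemize}
\item[\rm(i)] $\mathsf C$ is a limit of $R$-networks;
\item[\rm(ii)] $\mathsf C$ is a limit of $R$-circuits;
\item[\rm(iii)] $\mathsf C$ is a limit of channels that have an $R$-dilation.
\end{itemize}
In particular, a unitary channel is a limit of $R$-networks if and only if it respects $R$.
\end{theorem}

The proof is given after the next lemma.

\begin{remark}
We make no claim of efficiency. Each use of Proposition \ref{prop:step} exponentiates the dimension, so our networks have the size of a tower of exponentials. If some input influences every output, the shared state can be prepared by a gate at that input. We do not know whether a common source of entanglement can be avoided in general.
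\end{remark}

\begin{example}
A quantum cellular automaton on a finite graph, for instance a lattice of any dimension, respects the relation given by its neighbourhoods. Given entanglement, it can therefore be approximated with one round of messages inside those same neighbourhoods.
\end{example}

\begin{example}
Let $O_j$ be commuting observables, with $O_j$ supported on $I_j\subset I$. In Example \ref{ex:gates}, let $G_j$ shift a pointer $\hB_j$ according to the eigenspace of $O_j$. It follows that all the $O_j$ can be measured jointly in one round, with arbitrarily small error, in such a way that the $j$-th outcome is obtained from messages of the parties in $I_j$ only.
\end{example}

The next lemma passes from unitaries to subsystems. For a space of dimension $n$, the $n^2$ Weyl unitaries $w$ are orthogonal for the trace inner product, and $n^{-1}\sum_ww^*\otimes w$ is the swap.

\begin{lemma}\label{lem:extract}
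Let $V:\bigotimes_{i\in I}\hA_i\to\hK=\bigotimes_{s\in S}\hK_s$ be an isometry, and let $S_i\subset S$ be disjoint. Suppose that for each Weyl unitary $w$ of $\hA_i$ there is a unitary $\tilde w$ supported on $S_i$ with $\no{\tilde wV-Vw}\le\delta$. Put $\hK_{S_i}=\bigotimes_{s\in S_i}\hK_s$. Then there exist isometries $Y_i:\hK_{S_i}\to\hA_i\otimes\bar\hA_i\otimes\hK_{S_i}$ and a unit vector $\omega\in\bar\hA\otimes\hK$ such that
\[
\Big\|\Big(\bigotimes_iY_i\Big)V\psi-\psi\otimes\omega\Big\|\le|I|\,\delta\no\psi\qquad\forall\psi\in\hA .
\]
\end{lemma}

\begin{proof}
Let $n_i=\dim\hA_i$ and $\Phi_i=n_i^{-1/2}\kket\one\in\hA_i\otimes\bar\hA_i$. The vectors $(w^*\otimes\one)\Phi_i$ are orthonormal, so
\[
Y_i\kappa=\frac1{n_i}\sum_w(w^*\otimes\one)\Phi_i\otimes\tilde w\kappa
\]
defines an isometry. Let $Y_i^0$ be the isometry on $\hA$ given by the same formula with $w$ in place of $\tilde w$. Orthonormality gives $\no{Y_iV-(\one\otimes V)Y_i^0}\le\delta$. Now $Y_i^0$ appends $\Phi_i$ and swaps its first half with the input $\hA_i$. Hence the product of the $Y_i^0$ moves $\psi$ to the new copy of $\hA$, and leaves $\Phi=\bigotimes_i\Phi_i$ on the old copy and $\bar\hA$. Take $\omega=(V\otimes\one)\Phi$, with the factors reordered, and add the $|I|$ errors.
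\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Clearly (i) implies (ii). To see that (ii) implies (iii), replace each gate of an $R$-circuit by a unitary, with an ancilla in a pure state and a discarded system. Collect the ancillas in $\hP$ and the discarded systems in $\hF$. An operator on $\hB_j$, pulled back through the resulting circuit, acts only on $\hP$ and on the inputs with a path to $j$. Thus we have an $R$-dilation.

Now let $U:\hA\to\hB$ be a unitary that respects $R$. Consider the unitaries on $\hA$ given by
\[
u_{(i,w)}=w\quad(w\text{ a Weyl unitary of }\hA_i),\qquad
u_{(j,w)}=U^*wU\quad(w\text{ a Weyl unitary of }\hB_j).
\]
Declare two indices to be related by $\perp$ if they belong to two different inputs, to two different outputs, or to an input $i$ and an output $j$ with $(i,j)\notin R$. By Eq.~\eqref{eq:noinfl} this is a $\perp$-family. Take a $\delta$-localization with isometry $V$. For $k\in I\cup J$, let $S_k$ be the union of the sets $S_{(k,w)}$. The sets $S_i$ are disjoint, the sets $S_j$ are disjoint, and $S_i\cap S_j=\emptyset$ unless $(i,j)\in R$.

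Lemma \ref{lem:extract}, applied to $V$, gives isometries $Y_i$ and a vector $\omega$. Applied to $VU^*:\hB\to\hK$, it gives isometries $Y_j$ and a vector $\omega'$ with
\[
\Big\|\Big(\bigotimes_jY_j\Big)V\psi-U\psi\otimes\omega'\Big\|\le|J|\,\delta\no\psi .
\]
Define an $R$-network as follows.
\begin{enumerate}
\item The shared state is $\omega$. Sender $i$ holds $\bar\hA_i$ and the sites in $S_i$. Receiver $j$ holds the sites in $S_j\setminus\bigcup_iS_i$. The other sites are discarded.
\item Sender $i$ applies, to the input and to its part of $\omega$, a channel that is a left inverse of $Y_i\cdot Y_i^*$. It sends the sites in $S_i\cap S_j$ to receiver $j$, and discards the rest.
\item Receiver $j$ applies $Y_j$ and keeps $\hB_j$.
\end{enumerate}
Before anything is discarded, the senders implement $V\cdot V^*$ with error at most $2|I|\delta$. The receivers turn $V\cdot V^*$ into $U\cdot U^*$ with error at most $2|J|\delta$. As $\delta$ is arbitrary, $U\cdot U^*$ is a limit of $R$-networks.

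Next, let $(U,p)$ be an $R$-dilation. Regard $\hP$ as an extra input and $\hF$ as an extra output, and add to $R$ all pairs involving them. Approximate $U$ by a network for the enlarged relation. Then feed $p$ to the extra sender, whose action becomes part of the preparation of the shared state, and discard everything addressed to the extra receiver. The result is an $R$-network, and the error has not increased. Hence (iii) implies (i).

Finally, a unitary channel that is a limit of $R$-networks respects $R$, because no-signalling conditions are preserved under limits.
\end{proof}

\subsection{An application of Theorem \ref{thm:main}: supermaps with partially ordered slots}

Consider a deterministic supermap whose slots are the vertices of a directed acyclic graph. Its Choi operator is also the Choi operator of a channel $\mathsf C$, going from the global input and the outputs of the slots to the global output and the inputs of the slots \cite{CDP2,BLO}. The action of the supermap is linear, hence continuous, in $\mathsf C$. Let $R$ relate the output of slot $k$ to the input of slot $l$ when $k\to l$ is an arrow, and let it contain all pairs involving the global input or the global output.

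Inserting devices in the slots of an $R$-network gives an acyclic circuit, in which
\begin{enumerate}
\item an initial channel distributes the global input, together with entanglement;
\item each device is preceded by a channel that collects the messages on the incoming arrows, and followed by a channel that produces the messages on the outgoing arrows;
\item a final channel assembles the global output.
\end{enumerate}
For one slot this is a circuit of the form \eqref{eq:oneslot}. Theorem \ref{thm:main} immediately gives the following.

\begin{corollary}
A supermap is a limit of such circuits if and only if $\mathsf C$ is a limit of channels with an $R$-dilation. This holds in particular whenever $\mathsf C$ is unitary and its influences between slots follow the arrows of the graph.
\end{corollary}

\subsection{An application of Theorem \ref{thm:main}: summoning subsystems}

Hayden and May \cite{HM} determined when a quantum system can be summoned to one of several spacetime locations, an instance of the relativistic tasks of \cite{Kent}. We consider arbitrary overlapping subsystems, several of which may be requested at once.

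Let $\iota_v:\Lin{\hB_v}\to\Lin\hH$, $v=1,\dots,n$, be unital $*$-homomorphisms. The system $\hH$ may be connected to every receiver. A request bit is issued for each $v$. A reflexive relation $R$ specifies that request $v$ can reach receiver $w$ when $(v,w)\in R$. It is promised that the ranges of the requested $\iota_v$ commute. The task is to deliver the requested subsystems jointly: in the Heisenberg picture, the channel from $\hH$ to the requested outputs must be $\bigotimes_vb_v\mapsto\prod_v\iota_v(b_v)$.

\begin{corollary}
The task can be performed with arbitrarily small error if and only if $(v,w)\in R$ or $(w,v)\in R$ whenever the ranges of $\iota_v$ and $\iota_w$ do not commute.
\end{corollary}

\begin{proof}
Assume the condition. Call $v$ active if it is requested and there is no requested $w\ne v$ with $(w,v)\in R$ whose subsystem fails to commute with that of $v$. Let $G_v$ swap $\hB_v$ with the subsystem $\iota_v$, controlled on $v$ being active. Two noncommuting subsystems are never both active, so the $G_v$ commute. Under the promise, every requested $v$ is active. Now apply Example \ref{ex:gates} and Theorem \ref{thm:main}.

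Conversely, suppose that neither $(v,w)$ nor $(w,v)$ is in $R$, and request both $v$ and $w$. Each of the two receivers behaves as if its own request were the only one. Letting the error tend to zero along a subsequence, we get a unital completely positive map on $\Lin{\hB_v}\otimes\Lin{\hB_w}$ that restricts to $\iota_v$ and $\iota_w$. Both factors lie in its multiplicative domain, so the two ranges commute.
\end{proof}

\section{Failure of exact dilation}\label{sec:exact}

Take nine qubits $\hX_j,\hQ_j,\hB_j$, $j=1,2,3$. On $\hQ=\hQ_1\otimes\hQ_2\otimes\hQ_3$ put
\[
\Gamma=\sigma_z\otimes\sigma_z\otimes\sigma_z,\qquad T_\theta=e^{i\theta\Gamma}=\cos\theta\,\one+i\sin\theta\,\Gamma .
\]
Let $\Sigma_j$ be the swap of $\hQ_j$ and $\hB_j$. Define a gate $G_j$, controlled on the two qubits $\hX_i$ with $i\ne j$. It applies $\Sigma_j$ if both are $0$, it applies $T_\theta^*\Sigma_jT_\theta$ if both are $1$, and it does nothing otherwise.

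Any two of these gates share a control qubit, so they never apply swaps of different kinds. Hence they commute. We regard
\[
U_\theta=G_1G_2G_3
\]
as a unitary with the four inputs $\hX_1,\hX_2,\hX_3,\hQ\otimes\hB$ and the four outputs $\hB_1,\hB_2,\hB_3,\hQ\otimes\hX$, where $\hB=\bigotimes_j\hB_j$ and $\hX=\bigotimes_j\hX_j$. By Example \ref{ex:gates}, the input $\hX_j$ does not influence the output $\hB_j$.

\begin{theorem}[No exact causal decomposition]\label{thm:exact}
Suppose that $\cos\theta$ is transcendental, as it is for $\theta=1$. Then every circuit of quantum operations with finite dimensional wires that implements $U_\theta$ has a directed path from the input $\hX_j$ to the output $\hB_j$ for some $j$.
\end{theorem}

\begin{remark}
Quantum operations are completely positive and trace non-increasing. Consider an extended circuit of \cite{LB}, or a unitary routed circuit of \cite{VKB}, and let each wire carry the direct sum of its sectors. Each box is then a partial isometry, hence a quantum operation. Therefore Theorem \ref{thm:exact} disproves the Lorenz--Barrett hypothesis. By compactness, it also shows that the dimensions of the networks in Theorem \ref{thm:main} cannot stay bounded as the error tends to zero.
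\end{remark}

The proof is a rigidity argument in the spirit of the Eastin--Knill theorem \cite{EK}. We first put the circuit in a normal form.

\begin{lemma}\label{lem:normal}
Suppose that $U_\theta$ has a circuit as in Theorem \ref{thm:exact} with none of the three paths. Then there exist isometries
\[
V:\hQ\to\bigotimes_{i=1}^3\hK_i,\qquad
E_i^s:\hK_i\to\bigotimes_{j\ne i}\hK_{ij},\qquad
D_j:\bigotimes_{i\ne j}\hK_{ij}\to\hB_j\otimes\hF_j
\]
and unit vectors $\omega_s\in\bigotimes_j\hF_j$, for $s=0,1$, such that
\begin{equation}\label{eq:normal}
DE^sV\psi=(T_\theta)^s\psi\otimes\omega_s\qquad\forall\psi\in\hQ,\quad s=0,1 .
\end{equation}
Here $D=\bigotimes_jD_j$, $E^s=\bigotimes_iE_i^s$, and $\hB_j$ is identified with $\hQ_j$.
\end{lemma}

\begin{proof}
Complete each operation to a channel by adding a completely positive map. The new circuit implements a channel that differs from $U_\theta\cdot U_\theta^*$ by a completely positive map. Both are trace preserving, so the difference is zero. We may thus assume that all gates are channels. Discard the fourth output, and delete the gates that have no path to any output $\hB_j$.

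Label each remaining gate by the set of those $i$ for which there is a path to it from $\hX_i$. Labels increase along wires. No label is $\{1,2,3\}$, and a gate labelled $\{1,2,3\}\setminus\{j\}$ can reach only the output $\hB_j$. Merge the gates having the same label, and route through the intermediate layers any wire that skips them. This gives three layers, with labels of size $0$, $1$ and $2$.

Prepare the input $\hB$ in the state $\ket{000}$ and all three controls in the state $\ket s$. Replace the merged gates by Stinespring isometries, forwarding all environments to the last layer. We obtain $V$, $E_i^s$ and $D_j$. With these inputs, $U_\theta$ induces the unitary channel of $(T_\theta)^s$ from $\hQ$ to $\hB$. Every Stinespring isometry of this channel has the form \eqref{eq:normal}.
\end{proof}

\begin{lemma}\label{lem:rigid}
Fix the spaces in Lemma \ref{lem:normal}. Along any differentiable curve $(\theta,V,E_i^s,D_j,\omega_s)$ of solutions of Eq.~\eqref{eq:normal}, we have $\dot\theta=0$.
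\end{lemma}

\begin{proof}
We use the following observation. Let $W$ be an isometry defined on $\hQ$. Suppose that $MW=Wm$, where $M$ is self-adjoint and $m$ is a self-adjoint unitary that anticommutes with $\Gamma$. If $O$ commutes with $M$, then $W^*OW$ commutes with $m$, and consequently
\begin{equation}\label{eq:zero}
\tr(\Gamma\,W^*OW)=0 .
\end{equation}

Let $\xi_k$ be the Pauli operator $\sigma_x$ on the $k$-th qubit. Both $\xi_k$ and $T_\theta^*\xi_kT_\theta$ anticommute with $\Gamma$. By Eq.~\eqref{eq:normal}, the operator $M_k=D_k^*\xi_kD_k$ satisfies
\[
M_k\,E^sV=E^sV\,(T_\theta)^{-s}\xi_k(T_\theta)^s,\qquad\qquad(E^{0*}M_kE^0)\,V=V\xi_k .
\]
An operator $O$ on the domain of $D_j$ commutes with $M_k$ for $k\ne j$, so Eq.~\eqref{eq:zero} holds for it with $W=E^sV$. The operator $E^{0*}M_iE^0$ acts as the identity on $\hK_i$, so Eq.~\eqref{eq:zero} also holds with $W=V$ for every $O$ on $\hK_i$.

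Now differentiate both sides of Eq.~\eqref{eq:normal}, and multiply on the left by $(DE^sV)^*$. We get
\[
V^*\dot V+\sum_iV^*(E_i^{s*}\dot E_i^s)V+\sum_j(E^sV)^*(D_j^*\dot D_j)(E^sV)
=is\dot\theta\,\Gamma+\langle\omega_s,\dot\omega_s\rangle\one .
\]
Multiply by $\Gamma$ and take the trace. Both sums vanish, and we are left with $\tr(\Gamma V^*\dot V)=8is\dot\theta$ for $s=0$ and for $s=1$. The left side does not depend on $s$, so $\dot\theta=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exact}]
Suppose that there is a circuit with none of the three paths, and fix the spaces given by Lemma \ref{lem:normal}. Consider all solutions of Eq.~\eqref{eq:normal} on these spaces, with $\theta$ variable. As coordinates take $\cos\theta$, $\sin\theta$, and the real and imaginary parts of the entries of the isometries and of the unit vectors. The solutions form a real algebraic set defined by polynomials with rational coefficients.

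We use two standard facts from Chapter 2 of \cite{BCR}. First, a real algebraic set has finitely many connected components, and any two points of a component are joined by a continuous path that is differentiable outside a finite set. By Lemma \ref{lem:rigid}, it follows that $\cos\theta$ takes finitely many values on our set. Second, by the Tarski--Seidenberg theorem, the set of these values is a Boolean combination of sets defined by polynomial inequalities with rational coefficients. A finite set of this kind consists of algebraic numbers, which contradicts the hypothesis. Finally, $\cos1$ is transcendental by Lindemann's theorem.
\end{proof}

\section{Failure in infinite dimension}\label{sec:infinite}

The one-slot dilation theorem survives on separable Hilbert spaces \cite{CTU}. Theorem \ref{thm:main} does not.

\begin{proposition}\label{prop:infinite}
There exist a causal structure $R$ and a unitary on separable Hilbert spaces that respects $R$, but is at positive distance from the set of all $R$-circuits of normal channels on separable Hilbert spaces.
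\end{proposition}

\begin{proof}
By \cite{MIP}, there exist a separable Hilbert space $\hP_0$, a unit vector $\psi$ in it, and two finite families of projective measurements $(P^x_a)_a$ and $(Q^y_b)_b$ with finitely many outcomes, with the following properties. Every $P^x_a$ commutes with every $Q^y_b$, and the correlation $p(a,b|x,y)=\langle\psi,P^x_aQ^y_b\psi\rangle$ lies outside the closure of the finite dimensional tensor product correlations. This closure contains the infinite dimensional tensor product correlations \cite{ScW}.

In Example \ref{ex:gates}, let $G_1$ shift a pointer $\hB_1$ by the outcome of $(P^x_a)_a$, with $x$ read from the input $\hA_1$. Define $G_2$ likewise from $(Q^y_b)_b$, $\hB_2$ and $\hA_2$. For $U=G_1G_2$, the input $\hA_1$ does not influence $\hB_2$, and $\hA_2$ does not influence $\hB_1$. Let $R$ consist of all the other pairs, with $\hP$ and $\hF$ counted as an input and an output. When $\hP_0$ is prepared in $\psi$ and the pointers start at zero, $U$ produces $p$.

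In an $R$-circuit, merge the gates according to which of $\hA_1,\hA_2$ lie in their past, as in Lemma \ref{lem:normal}. On the same inputs, the circuit then prepares a bipartite state independent of $x$ and $y$, measures one part according to $x$, and measures the other according to $y$. Its correlation is of tensor product form, so it stays at a distance from $p$ that is bounded below by a positive constant.
\end{proof}

\end{document}
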